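\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The uniform Littlewood problem in every dimension]{Fiberwise non-divergent orbits and the uniform Littlewood problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Uniform Littlewood's Conjecture is known to be false for two numbers. We study it for $n\ge3$ numbers, where measure rigidity applies to the fibers. We prove that it fails, on a residual set of positive Hausdorff dimension, for every explicit cone of weights $|w_i-w_j|\le\delta$ with $\delta<1/(n-1)$.

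The counterexamples are limits of rational lattices, and we find the exact growth rate of these lattices: there are $H^{n-n(n-1)\delta+o(1)}$ of index at most $H$. It follows that in dimensions $n\ge3$ the analogue of Zaremba's conjecture fails for all but $H^{o(1)}$ moduli up to $H$. The conjecture for the full cone remains open, and we show that it would rule out all but finitely many moduli.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fiberwise non-divergent orbits in higher rank}
Let $n\ge2$, and let $X_d=\SL_d(\RR)/\SL_d(\ZZ)$ be the space of unimodular lattices in $\RR^d$. We write $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the distance to the nearest integer. For $\alpha\in\RR^n$ put
\[
x_\alpha:=\begin{pmatrix}I_n&\alpha\\0&1\end{pmatrix}\ZZ^{n+1}\in X_{n+1}.
\]
Let $\Delta:=\{w\in\RR_{\ge0}^n:\sum_iw_i=1\}$ be the simplex of weights. Throughout, $W$ is a nonempty compact convex subset of $\Delta$. It defines a cone of diagonal matrices, which is the union of the fibers
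\[
L_{W,Q}:=\{\diag(Q^{w_1},\dots,Q^{w_n},Q^{-1}):w\in W\},\qquad Q\ge1 .
\]
In the terminology of Kleinbock and Wu \cite{KW}, the orbit of $x_\alpha$ under this cone is \emph{fiberwise non-divergent} if one compact set contains $L_{W,Q}x_\alpha$ for arbitrarily large $Q$. By Mahler's criterion this happens exactly when $\alpha$ belongs to
\[
E(W):=\Big\{\alpha:\limsup_{Q\to\infty}D_W(\alpha,Q)>0\Big\},
\]
where
\[
D_W(\alpha,Q):=\min_{1\le q\le Q}\ \min_{w\in W}\ \max_i\,Q^{w_i}\|q\alpha_i\| .
\]
The Uniform Littlewood's Conjecture, which comes from a question of Bandi, Fregoli and Kleinbock \cite{BFK}, asserts that $E(\Delta)=\varnothing$.

For $n=2$ the picture is now fairly complete. Kleinbock and Wu \cite{KW} found a dense set of fiberwise non-divergent points in $X_3$, but could not take them of the form $x_\alpha$. Schleischitz \cite{Sch} then proved that $E(\Delta)$ is residual, and Moshchevitin \cite{Mos} gave a simpler proof. Shulga \cite{Shu} showed that this set has Hausdorff dimension at least $3/2$, and Neckrasov, Wu and Yang \cite{NWY} showed that it is hyperplane absolute winning.

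In those results the fibers are one-dimensional, and one-parameter flows have an abundance of bounded orbits. If $n\ge3$ and $W$ has interior, the fibers are open pieces of cosets of a diagonal group of rank $n-1\ge2$. Wang and Wei \cite{WW} recently constructed unusual bounded orbits of this group, but not through points $x_\alpha$. We are not aware of any earlier proof that $E(W)\ne\varnothing$ in this situation.

To state our results, set
\[
m_{ji}:=\max_{w\in W}(w_j-w_i),\qquad
\sigma_i:=1-\sum_{j\ne i}m_{ji},\qquad \sigma:=\sum_i\sigma_i ,
\]
and let $\bar w$ be the largest coordinate of a point of $W$. Note that $\sigma_i\le nw_i$ for every $w\in W$, so $\sigma\le n$. The main example is
\[
W_\delta:=\{w\in\Delta:|w_i-w_j|\le\delta\text{ for all }i,j\},\qquad 0<\delta\le\tfrac1{n-1}.
\]
It satisfies $\sigma_i=1-(n-1)\delta=n\min_{W_\delta}w_i$ and $\bar w=(1+(n-1)\delta)/n$. At $\delta=1/(n-1)$ the polytope $W_\delta$ is inscribed in $\Delta$, touching every facet. For $n=2$ it is then all of $\Delta$.

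\begin{theorem}\label{T:main}
Let $n\ge2$, and suppose that $\sigma_i>0$ for all $i$. Then $E(W)$ is residual in $\RR^n$. If moreover $W$ contains the barycenter of $\Delta$, then the intersection of $E(W)$ with any nonempty open set has Hausdorff dimension at least
\begin{equation}\label{E:dim}
\min\Big\{\frac{n}{n+1-\sigma},\ \frac{1+\sigma}{1+\bar w}\Big\}.
\end{equation}
\end{theorem}

The hypothesis holds for a neighborhood of any weight with positive coordinates, and for $W_\delta$ whenever $\delta<1/(n-1)$. For these $W_\delta$ the bound \eqref{E:dim} is at least $n/(n+2)$, and it tends to $n$ as $\delta\to0$.

The vectors in Theorem \ref{T:main} come from \emph{integration lattices}, that is, lattices $\Lambda\supseteq\ZZ^n$ in $\RR^n$. We write $N=N(\Lambda)$ for the index $[\Lambda:\ZZ^n]$, and call $\Lambda$ \emph{cyclic} if $\Lambda/\ZZ^n$ is cyclic. We say that $\Lambda$ is \emph{$(W,c)$-good} if
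\[
\max_iN^{w_i}|x_i|\ge c\qquad\text{for all }w\in W\text{ and }x\in\Lambda\smallsetminus\{0\}.
\]
Let $R_W(c,H)$ be the number of such lattices with $N\le H$. Our second theorem determines its growth exponent, and so explains the threshold $1/(n-1)$.

\begin{theorem}\label{T:count}
For each $n\ge2$ there is $c_n\in(0,1]$ with the following properties.
\begin{enumerate}
\item[\rm(1)] If $\sigma_i>0$ for all $i$, then $R_W(c_n,H)\gg H^{\sigma}$ for large $H$, even if only cyclic lattices are counted.
\item[\rm(2)] If $n\ge3$ and $W$ has nonempty interior in $\Delta$, then for all $c,\eps>0$,
\[
R_W(c,H)\ll H^{\,n\sum_i\min_Ww_i+\eps}.
\]
\end{enumerate}
In particular, for $n\ge3$, $0<c\le c_n$ and $0<\delta\le1/(n-1)$,
\[
R_{W_\delta}(c,H)=H^{\,n-n(n-1)\delta+o(1)}\qquad(H\to\infty).
\]
\end{theorem}

At $\delta=1/(n-1)$ the lower bound in the last formula is supplied by $\Lambda=\ZZ^n$.

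\subsection{Applications towards the conjectures of Littlewood and Zaremba}
In arithmetic terms, the Uniform Littlewood's Conjecture says that
\begin{equation}\label{E:ULC}
\lim_{Q\to\infty}Q\min_{1\le q\le Q}\|q\alpha_1\|\cdots\|q\alpha_n\|=0\qquad\text{for all }\alpha\in\RR^n .
\end{equation}
It fails in every dimension once very small factors are rounded up.

\begin{corollary}\label{C:trunc}
Let $n\ge2$ and $1/n<a<1/(n-1)$. The set of $\alpha\in\RR^n$ with
\[
\limsup_{Q\to\infty}\ Q\min_{1\le q\le Q}\ \prod_{i=1}^n\max\{\|q\alpha_i\|,Q^{-a}\}>0
\]
is residual and has Hausdorff dimension at least $n/(n+2)$.
\end{corollary}

The \emph{Zaremba index} of an integration lattice $\Lambda$ with dual lattice $\Lambda^*$ is
\[
\rho(\Lambda):=\min_{k\in\Lambda^*\smallsetminus\{0\}}\ \prod_i\max\{1,|k_i|\}.
\]
For $n=2$, Zaremba's conjecture asks for a cyclic lattice of each index $N$ with $\rho\gg N$. Bourgain and Kontorovich \cite{BK} proved this for a set of $N$ of density one. In higher dimensions the situation is reversed.

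\begin{corollary}\label{C:Zar}
Let $n\ge3$ and $c,\eps>0$. There are $O(H^\eps)$ integration lattices with $N\le H$ and $\rho(\Lambda)\ge cN$. In particular, all but $O(H^\eps)$ integers $N\le H$ are the index of no such lattice.
\end{corollary}

Closely related bounds for the exceptions to the discrete Littlewood conjecture, for one modulus at a time, are discussed in \cite{Lin,Shk,Ill}. The count here runs over all moduli at once.

Our last result shows what stands between Corollary \ref{C:trunc} and \eqref{E:ULC}.

\begin{theorem}\label{T:full}
Let $n\ge2$. Suppose that for some $c>0$ there are infinitely many cyclic lattices in $\RR^n$ with $\rho(\Lambda)\ge cN(\Lambda)$. Then the counterexamples to \eqref{E:ULC} form a residual set of Hausdorff dimension at least $1/2$.
\end{theorem}

For $n=2$ the Fibonacci lattices satisfy the hypothesis, and we recover the disproof of \cite{Sch,Mos}. For $n\ge3$, a proof of \eqref{E:ULC} outside a meager set would already show that $\rho=o(N)$ for all cyclic lattices.

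\begin{remark}
We do not decide \eqref{E:ULC} for $n\ge3$, and we prove nothing new about Littlewood's conjecture itself. Theorem \ref{T:count} is sharp for the growth of good lattices, but it does not show that $E(W)$ is empty beyond the threshold. We do not claim that \eqref{E:dim} is optimal.
\end{remark}

\subsection{The Structure of the Paper}
Section \ref{S:lower} constructs good lattices from a totally real field of degree $n$. Approximating algebraic lattices by rational ones is a classical idea in numerical integration; see \cite{HW}. Section \ref{S:gen} turns each good lattice into a nearly dense set of vectors by varying its generator. As in \cite{Sch}, the counterexamples are then limits of rational points, and the passage to the limit is a nesting argument like those of \cite{KW,Sch}. Section \ref{S:upper} proves the upper bound from the measure rigidity theorem of Einsiedler, Katok and Lindenstrauss \cite{EKL}. Section \ref{S:apps} contains the applications, and Appendix \ref{A:sieve} proves a sieve lemma.

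We use the following form of Mahler's criterion repeatedly. A unimodular lattice with no nonzero vector of norm less than $c$ has a basis of norm $O_c(1)$. Consequently, any cube of large side $\ell$ contains a set of lattice points whose coordinates in this basis fill out $z+\{0,\dots,K-1\}^n$, where $z\in\ZZ^n$ and $K\asymp_c\ell$.

\section{Number Field Arguments: Proof of Theorem \ref{T:count}(1)}\label{S:lower}

Fix a totally real number field of degree $n$. Let $\cM\subset\RR^n$ be the Minkowski embedding of its ring of integers, scaled to have covolume one. Norms of nonzero algebraic integers are nonzero integers, so there is $\kappa\in(0,1]$ with $|x_1\cdots x_n|\ge\kappa^n$ on $\cM\smallsetminus\{0\}$. Hence
\begin{equation}\label{E:adm}
|ax|\ge\kappa\quad\text{for all }x\in\cM\smallsetminus\{0\}\text{ and diagonal }a\in\SL_n(\RR).
\end{equation}
Put $c_n:=2^{-n}\kappa/3$.

The plan is to choose $n$ vectors of $\cM$ close to the coordinate axes, and to move them onto the standard basis. The next lemma will make the resulting lattice cyclic. Call a tuple in $\ZZ^n$ \emph{primitive} if it is part of a basis.

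\begin{lemma}\label{L:sieve}
Let $0\le k\le n-2$ and $\theta>0$, and let $B$ be large in terms of $n$ and $\theta$. Let $(f_1,\dots,f_k)$ be primitive, let $z\in\ZZ^n$, and suppose that all these vectors have norm at most $B$. If $B^\theta\le K\le B$, then $(f_1,\dots,f_k,x)$ is primitive for at least half of the points $x\in z+\{0,\dots,K-1\}^n$.
\end{lemma}

The proof is in Appendix \ref{A:sieve}. Applying the next proposition with $3^{-n}H$ in place of $H$ proves Theorem \ref{T:count}(1).

\begin{proposition}\label{P:lower}
Suppose that $\sigma_i>0$ for all $i$. For large $H$ there are $\gg H^\sigma$ cyclic $(W,c_n)$-good lattices with $2^{-n}H\le N\le3^nH$.
\end{proposition}

\begin{proof}
Consider the boxes
\[
B_i:=\Big\{x\in\RR^n:\ H^{1/n}\le x_i\le2H^{1/n},\quad |x_j|\le\tfrac1{2n}H^{1/n-m_{ji}}\ \ (j\ne i)\Big\}.
\]
The volume of $B_i$ is $n^{1-n}H^{\sigma_i}$. Choose $v_i\in\cM\cap B_i$ for each $i$, and let $V$ be the matrix with columns $v_1,\dots,v_n$.

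\smallskip\noindent\emph{Every choice gives a good lattice.}
For $w\in W$ put
\[
b:=\diag(H^{w_1},\dots,H^{w_n}),\qquad g:=H^{-1/n}\,bVb^{-1}.
\]
The diagonal entries of $g$ lie in $[1,2]$. Since $w_j-w_i\le m_{ji}$, its other entries have absolute value at most $1/(2n)$. Thus $g$ is invertible, and the operator norms satisfy $|g|\le3$ and $|g^{-1}|\le2$.

The lattice $\Lambda:=V^{-1}\cM$ contains $\ZZ^n$ with index
\[
N=|\det V|=H|\det g|\in[2^{-n}H,3^nH].
\]
Furthermore
\[
b\Lambda=g^{-1}(H^{-1/n}b)\cM,\qquad \det(H^{-1/n}b)=1 .
\]
By \eqref{E:adm}, the nonzero vectors of $b\Lambda$ have norm at least $\kappa/3$. As $N^{w_i}\ge2^{-n}H^{w_i}$, the lattice $\Lambda$ is $(W,c_n)$-good.

\smallskip\noindent\emph{Many choices give a cyclic lattice.}
A diagonal matrix of determinant one, with entries $H^{O(1)}$, maps $B_i$ to a cube. By \eqref{E:adm} and Mahler's criterion, $\cM$ therefore has a basis in which $\cM\cap B_i$ contains a set $z+\{0,\dots,K_i-1\}^n$ with $K_i\asymp H^{\sigma_i/n}$. In this basis, the points of all the boxes have coordinates of size $H^{O(1)}$.

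Use Lemma \ref{L:sieve} to choose $v_1,\dots,v_{n-1}$ one after another, so that together they are part of a basis of $\cM$. Choose $v_n\in\cM\cap B_n$ arbitrarily. This can be done in $\gg\prod_iK_i^n\gg H^\sigma$ ways. The group $\Lambda/\ZZ^n\cong\cM/\sum_i\ZZ v_i$ is a quotient of $\cM/\sum_{i<n}\ZZ v_i\cong\ZZ$, so it is cyclic.

\smallskip\noindent\emph{Each lattice arises $O(1)$ times.}
Fix $w\in W$. If $V$ and $V'$ give the same lattice, then $V'V^{-1}$ preserves $\cM$. So $g'g^{-1}=bV'V^{-1}b^{-1}$ preserves $(H^{-1/n}b)\cM$, and it has norm at most $6$. This lattice has a bounded basis, and it has $O(1)$ vectors in any bounded set. Hence $V$ determines $V'$ up to $O(1)$ possibilities.
\end{proof}

The method stops here: if $\sigma_i<0$ and $H$ is large, then \eqref{E:adm} shows that $B_i$ contains no point of $\cM$.

\section{Varying the Generator: Proof of Theorem \ref{T:main}}\label{S:gen}

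A \emph{generator} of a cyclic lattice $\Lambda$ is a point $\xi\in\RR^n$ with $\Lambda=\ZZ^n+\ZZ\xi$. Goodness does not depend on the choice of generator, while the generators are spread throughout $\RR^n$. The following proposition exploits this. Together with Proposition \ref{P:lower} it proves Theorem \ref{T:main}, because $\sigma_i>0$ forces $w_i>0$ on $W$.

\begin{proposition}\label{P:gen}
Suppose that $W$ contains a point with positive coordinates, and let $0<c\le1\le C$ and $0\le\tau\le n$. Assume that, for arbitrarily large $H$, there are at least $H^\tau/C$ cyclic $(W,c)$-good lattices with $H/C\le N\le CH$. Then $E(W)$ is residual. If $W$ contains the barycenter, then $E(W)$ meets every nonempty open set in dimension at least
\[
s_0:=\min\Big\{\frac n{n+1-\tau},\ \frac{1+\tau}{1+\bar w}\Big\}.
\]
\end{proposition}

In this section, implied constants may depend on $n,c,C$.

\subsection{Step 1: Three properties of generators}

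\begin{lemma}\label{L:near}
Let $\xi$ generate a $(W,c)$-good lattice of index $N\ge2$. If $|\alpha-\xi|\le\frac c4N^{-1-\bar w}$, then $D_W(\alpha,N-1)\ge c/4$.
\end{lemma}

\begin{proof}
Let $1\le q<N$, $p\in\ZZ^n$ and $w\in W$. The vector $q\xi-p$ is a nonzero element of the lattice, so $N^{w_i}|q\xi_i-p_i|\ge c$ for some $i$. Replacing $\xi$ by $\alpha$ changes the left side by at most $c/4$. Finally, $(N-1)^{w_i}\ge N^{w_i}/2$.
\end{proof}

\begin{lemma}\label{L:dense}
Let $\eps>0$ and $w\in W$, and let $\Lambda$ be cyclic and $(W,c)$-good. If $N$ is large in terms of $n,c,\eps$, then every axis-parallel box with sides $N^{-w_i+\eps}$ contains a generator of $\Lambda$.
\end{lemma}

\begin{proof}
Apply Mahler's criterion to $\diag(N^{w_1},\dots,N^{w_n})\Lambda$. In a suitable basis of $\Lambda$, the box contains a set $z+\{0,\dots,K-1\}^n$ with $K\gg N^\eps$. In these coordinates, the surjection $\Lambda\to\Lambda/\ZZ^n\cong\ZZ/N\ZZ$ has the form $x\mapsto\sum_la_lx_l$. We need $x$ in the above set with this sum coprime to $N$.

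For each prime $p\mid N$ there is a largest index $l$ with $p\nmid a_l$. Let $N_l$ be the product of the primes for which this index is $l$. It suffices to choose $x_1,\dots,x_n$ in turn so that $\sum_{j\le l}a_jx_j$ is coprime to $N_l$ for every $l$. Since $a_l$ is invertible modulo $N_l$, each step amounts to finding an integer coprime to $N_l$ among $K$ consecutive integers. By inclusion--exclusion there are at least $K\varphi(N)/N-2^{\omega(N)}$ of them, and this is positive for large $N$.
\end{proof}

\begin{lemma}\label{L:sep}
Suppose that $W$ contains the barycenter. A cube of side $r$ contains $O(1+H^{n+1}r^n)$ points which generate a $(W,c)$-good lattice with $H/C\le N\le CH$.
\end{lemma}

\begin{proof}
It is enough to treat $r=H^{-1-1/n}$. Fix one such point $\xi_0$ in the cube, generating a lattice $\Lambda_0$ of index $N_0$. Any other one can be written as $\xi=p/N$, where $p\in\ZZ^n$ and $N$ is the index of its lattice. Then
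\[
N\xi_0-p\in\Lambda_0,\qquad |N\xi_0-p|\le CH^{-1/n}.
\]
Nonzero vectors of $\Lambda_0$ have norm at least $cN_0^{-1/n}$, so there are $O(1)$ possibilities for $N\xi_0-p$. This vector determines $N$ modulo $N_0$, which leaves $O(1)$ values of $N$. The vector and $N$ together determine $p$.
\end{proof}

\subsection{Step 2: Baire category}
Let $U_k$ be the union of the open cubes $|\alpha-\xi|<\frac c4N^{-1-\bar w}$, taken over all generators $\xi$ of $(W,c)$-good lattices with $N\ge k$. Lemma \ref{L:dense}, applied to a weight with positive coordinates, shows that $U_k$ is dense. By Lemma \ref{L:near} we have $\bigcap_kU_k\subseteq E(W)$. So $E(W)$ is residual.

\subsection{Step 3: Mass distribution}
Now suppose that $W$ contains the barycenter. Fix $0<s<s_0\le n$, and choose $\eps\in(0,1/n)$ with
\begin{equation}\label{E:eps}
s(1+\bar w)<1+\tau-n\eps,\qquad \frac{s(n+1-\tau)}n<1-n\eps .
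\end{equation}
We construct nested closed cubes $I$ with masses $\nu(I)\le|I|^s$, where $|I|$ denotes the side length. Start with any cube of side at most one in the given open set, and give it mass $|I|^s$.

Given $I$, take a value of $H$ as in the hypothesis which is very large in terms of $I$ and larger than twice the value used for its parent. Divide $I$ into equal cells of side $\ell\asymp H^{-1/n+\eps}$. For each cell and each of the $\ge H^\tau/C$ lattices, Lemma \ref{L:dense} provides a generator in the concentric cube of side $\ell/2$. Different lattices have different generators.

Put $r_0:=\frac c4(CH)^{-1-\bar w}$. Since $\bar w\ge1/n$, we have $r_0\le H^{-1-1/n}$. By Lemma \ref{L:sep}, we can therefore keep in every cell the same number $k\gg H^\tau$ of generators, at mutual distances at least $4r_0$. The children of $I$ are the cubes of side $2r_0$ centered at these points. They lie in $I$, and the gaps between them are at least $2r_0$.

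Divide $\nu(I)$ equally among the children. Each one receives mass $\ll_IH^{-1-\tau+n\eps}$. By \eqref{E:eps} this is at most $(2r_0)^s$ for large $H$, so the construction can continue. In the limit we obtain a non-atomic measure $\nu$ on a Cantor set. By Lemma \ref{L:near}, this set lies in $E(W)$.

Let $J$ be a cube of side $r$ with $\nu(J)>0$. Let $I$ be the first cube of the construction such that $J$ meets at least two children of $I$. Then $\nu(J)=\nu(J\cap I)$ and $r\ge2r_0$. There are three cases.

If $r\ge|I|$, then $\nu(J)\le|I|^s\le r^s$.

If $\ell\le r<|I|$, then $J$ meets $O((r/\ell)^n)$ cells. Hence $\nu(J)\ll|I|^s(r/|I|)^n\le r^s$.

If $r<\ell$, then $J$ meets $O(1)$ cells, each of mass $\ll_IH^{-1+n\eps}$. Using Lemma \ref{L:sep} and the inequality $\min\{1,y\}\le y^{s/n}$, we get
\begin{align*}
\nu(J)&\ll_IH^{-1+n\eps}\min\{1,\ H^{-\tau}+H^{n+1-\tau}r^n\}\\
&\le H^{-1-\tau+n\eps}+H^{-1+n\eps+s(n+1-\tau)/n}\,r^s .
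\end{align*}
By \eqref{E:eps} and $r\ge2r_0$, the last expression is at most $r^s$ times a negative power of $H$, up to a constant. So $\nu(J)\le r^s$ if $H$ was chosen large enough in terms of $I$.

Thus $\nu(J)\ll r^s$ in all cases, with a constant independent of $I$. The mass distribution principle gives dimension at least $s$. Letting $s\to s_0$ completes the proof of Proposition \ref{P:gen}.\qed

\section{Entropy Arguments: Proof of Theorem \ref{T:count}(2)}\label{S:upper}

Let $n\ge3$. Let $A\subset\SL_n(\RR)$ be the positive diagonal group and $\mathfrak a$ its Lie algebra.

\subsection{Step 1: Zero entropy}
We need two facts from \cite{EKL}. First, an $A$-invariant and ergodic probability measure on $X_n$ which has positive entropy for some element of $A$ is not compactly supported \cite[Corollary 1.4]{EKL}. Second, entropy is upper semi-continuous on measures supported in a fixed compact set \cite[Section 9]{EKL}. The following consequence is also due to them.

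\begin{lemma}\label{L:EKL}
If $Y\subset X_n$ is nonempty, compact and $A$-invariant, then $h_{top}(a|_Y)=0$ for every $a\in A$.
\end{lemma}

\begin{proof}
Otherwise the variational principle gives an $a$-invariant probability measure on $Y$ with positive entropy. Its averages over large boxes in $A$ have the same entropy. A weak-$*$ limit of these averages is $A$-invariant, and it has positive entropy by upper semi-continuity. One of its $A$-ergodic components then contradicts the first fact.
\end{proof}

\subsection{Step 2: Counting changes of basis}
Fix a compact set $\cK\subset X_n$. For each $y\in\cK$ choose $h(y)\in\SL_n(\RR)$ with $h(y)\ZZ^n=y$, so that all the $h(y)$ lie in one compact set. Whenever $y$ and $ay$ are in $\cK$, define
\[
\gamma(y,a):=h(ay)^{-1}a\,h(y)\in\SL_n(\ZZ).
\]
Then $\gamma(y,aa')=\gamma(a'y,a)\gamma(y,a')$ whenever all three terms are defined. Put
\[
Y_R:=\{y:\exp(u)y\in\cK\text{ for all }u\in\mathfrak a\text{ with }|u|\le R\}.
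\]

\begin{lemma}\label{L:transition}
For every $v\in\mathfrak a$ and $\eps>0$ there is $R>0$ with the following property. For each $T>0$, as $y$ ranges over the points with $\exp(tv)y\in Y_R$ for all $0\le t\le T$, the matrix $\gamma(y,\exp(Tv))$ takes $O(e^{\eps T})$ values.
\end{lemma}

\begin{proof}
The compact sets $Y_R$ decrease to an $A$-invariant set $Y$. If $Y$ is empty, then so is some $Y_R$, and there is nothing to prove.

Otherwise put $a=\exp v$. Choose a bounded open neighborhood $U$ of the identity such that $g\mapsto gy$ is injective on $U\cup aUa^{-1}$ for every $y\in Y$. By Lemma \ref{L:EKL}, for all large integers $L$ the set $Y$ is covered by at most $e^{\eps L/2}$ open sets
\[
\mathcal B(y):=\{y':a^ky'\in Ua^ky\text{ for }0\le k\le L\},\qquad y\in Y.
\]
By injectivity and induction on $k$, each $y'\in\mathcal B(y)$ has the form $gy$ with $a^kga^{-k}\in U$ for $0\le k\le L$. If $y'$ and $a^Ly'$ lie in $\cK$, it follows that
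\[
h(y')=g\,h(y)\beta_1,\qquad h(a^Ly')=(a^Lga^{-L})\,h(a^Ly)\beta_2 ,
\]
where $\beta_1,\beta_2$ belong to a finite set $F\subset\SL_n(\ZZ)$ that does not depend on $L$. Hence
\[
\gamma(y',a^L)=\beta_2^{-1}\gamma(y,a^L)\beta_1 .
\]

Fix $L$ so large that also $(\#F)^2\le e^{\eps L/2}$. By compactness, the chosen sets $\mathcal B(y)$ cover $Y_R$ for some $R$. So $\gamma(y',a^L)$ takes at most $e^{\eps L}$ values when $y',a^Ly'\in Y_R$. Now split $[0,T]$ into $\lfloor T/L\rfloor$ intervals of length $L$ and one shorter interval. The shorter interval contributes a bounded integer matrix, and the cocycle identity gives the result.
\end{proof}

\subsection{Step 3: Recovering the lattice}
It suffices to count the $(W,c)$-good lattices with $H/2<N\le H$ for large $H$, and then to sum dyadically. For such a lattice $\Lambda$ and $w\in W$, put
\[
d(w):=N^{1/n}\diag(H^{w_1-1/n},\dots,H^{w_n-1/n}),\qquad y(w):=d(w)\Lambda\in X_n .
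\]
Every $y(w)$ lies in the compact set $\cK$ of lattices with no nonzero vector of norm less than $c/2$.

Fix an interior point $w^0$ of $W$. For each $i$ fix an interior point $w^i$ with $w^i_i\le\min_Ww_i+\eps$. Put $T=\log H$ and $u_i=\diag(w^i-w^0)\in\mathfrak a$, so that $y(w^i)=\exp(Tu_i)y(w^0)$. The segment from $w^0$ to $w^i$ has positive distance from the boundary of $W$. Thus, for any fixed $R$ and all large $H$,
\[
\exp(tu_i)y(w^0)\in Y_R\qquad(0\le t\le T).
\]
By Lemma \ref{L:transition}, there are $O(H^\eps)$ possibilities for each of the matrices $\gamma_i:=\gamma(y(w^0),\exp(Tu_i))$.

Let $e_1,\dots,e_n$ be the standard basis, which lies in $\Lambda$. The vector $d(w^i)e_i\in y(w^i)$ has norm at most $H^{w^i_i}$. So there are $O(H^{nw^i_i})$ possibilities for the integer vector
\[
z_i:=h(y(w^i))^{-1}d(w^i)e_i .
\]
The $i$-th column of the matrix $G:=h(y(w^0))^{-1}d(w^0)$ is $\gamma_i^{-1}z_i$. Moreover $G$ determines the lattice, since $\Lambda=G^{-1}\ZZ^n$. The number of lattices is therefore
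\[
\ll\prod_iH^{nw^i_i+\eps}\le H^{\,n\sum_i\min_Ww_i+(n^2+n)\eps}.
\]
As $\eps$ is arbitrary, the proof is complete.\qed

\section{Transference Arguments: Proofs of the Applications}\label{S:apps}

\begin{lemma}\label{L:product}
Let $1/n\le a\le1$ and $W^a:=\{w\in\Delta:w_i\le a\text{ for all }i\}$. Every $\alpha\in E(W^a)$ satisfies the inequality of Corollary \ref{C:trunc}. The set $E(\Delta)$ is exactly the set of counterexamples to \eqref{E:ULC}.
\end{lemma}

\begin{proof}
Let $0<c\le1$ and $Q>1$. Put $M=\lceil2/c\rceil^n$ and $\eta=(c/2M)^n$. Suppose that $1\le q\le Q/M$, and that $t_i\ge\|q\alpha_i\|$ are positive numbers with $\prod_it_i\le\eta/Q$.

By Dirichlet's theorem there is $1\le l\le M$ such that $\|lq\alpha_i\|\le c/2$ for all $i$. Define $u_i\ge0$ by
\[
\min\{c/2,Mt_i\}=(c/2)Q^{-u_i}.
\]
Then $\|lq\alpha_i\|\le(c/2)Q^{-u_i}$ and $\sum_iu_i\ge1$. The weight $w=u/\sum_iu_i\in\Delta$ therefore satisfies $\max_iQ^{w_i}\|lq\alpha_i\|\le c/2$, and $lq\le Q$. If all $t_i\ge Q^{-a}$, then also $w_i\le u_i\le a$.

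Consequently, $D_{W^a}(\alpha,Q)\ge c$ implies
\[
\prod_i\max\{\|q\alpha_i\|,Q^{-a}\}>\eta/Q\qquad(1\le q\le Q/M).
\]
Likewise, $D_\Delta(\alpha,Q)\ge c$ implies $\prod_i\|q\alpha_i\|\ge\eta/Q$ in the same range. These give the required lower bounds at the scale $Q/M$. The converse for $\Delta$ follows from $Q\prod_i\|q\alpha_i\|\le(\max_iQ^{w_i}\|q\alpha_i\|)^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:trunc}]
On $W^a$ we have $1-(n-1)a\le w_i\le a$. Thus $W^a\subseteq W_\delta$ with $\delta=na-1<1/(n-1)$, and so $E(W_\delta)\subseteq E(W^a)$. Apply Theorem \ref{T:main} and Lemma \ref{L:product}.
\end{proof}

\begin{lemma}\label{L:dual}
For each $c\in(0,1]$ there is $c'\in(0,1]$ such that every integration lattice with $\rho(\Lambda)\ge cN$ is $(\Delta,c')$-good.
\end{lemma}

\begin{proof}
Let $w\in\Delta$ and $k\in\Lambda^*\smallsetminus\{0\}$, and put $\theta=\max_iN^{-w_i}|k_i|$. Suppose that $\theta\le1$. Since $\Lambda^*\subseteq\ZZ^n$, some $k_j$ is a nonzero integer, and $\max\{1,|k_j|\}\le\theta N^{w_j}$. Each other factor $\max\{1,|k_i|\}$ is at most $N^{w_i}$. Hence $cN\le\rho(\Lambda)\le\theta N$.

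So $\theta\ge c$ in all cases. The lattices $\diag(N^{-w_1},\dots,N^{-w_n})\Lambda^*$ therefore lie in a compact subset of $X_n$ that depends only on $c$. The same is then true of their duals.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Zar}]
Combine Lemma \ref{L:dual} with Theorem \ref{T:count}(2) for $W=\Delta$, where $\min_Ww_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:full}]
There are only finitely many integration lattices of a given index, so the indices of the given lattices are unbounded. By Lemma \ref{L:dual}, Proposition \ref{P:gen} applies with $W=\Delta$, $\tau=0$ and $\bar w=1$. It gives $s_0=1/2$. Now use Lemma \ref{L:product}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{L:sieve}}\label{A:sieve}

The argument is a simple case of Ekedahl's sieve \cite{Eke}. Put $\phi(x):=f_1\wedge\dots\wedge f_k\wedge x$. The tuple $(f_1,\dots,f_k,x)$ fails to be primitive exactly when some prime divides $\phi(x)$.

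Modulo any prime $p$, the linear map $\phi$ has rank $n-k\ge2$. So, if $p\mid\phi(x)$, some two coordinates of $x$ are determined modulo $p$ by the others. The proportion of $x$ with $p\mid\phi(x)$ is thus at most $(1/p+1/K)^2$. The primes $p\le K$ account for a proportion at most
\[
\sum_pp^{-2}+O\Big(\frac{\log K}K\Big)<0.46+o(1).
\]

Now consider primes $p>K$. After renumbering the coordinates of $x$, there are two coordinates $\phi_1,\phi_2$ of $\phi$ with
\[
d:=\phi_1(e_1)\phi_2(e_2)-\phi_2(e_1)\phi_1(e_2)\ne0 .
\]
The linear form $F(x):=\phi_1(e_1)\phi_2(x)-\phi_2(e_1)\phi_1(x)$ does not involve $x_1$, and its coefficient of $x_2$ is $d$. Both $d$ and the values of $F$ on our cube have size $B^{O(1)}$. Since $K\ge B^\theta$, a nonzero integer of this size has $O(1)$ prime factors larger than $K$.

The primes $p>K$ dividing $d$ therefore account for a proportion $O(K^{-2})$. The points with $F(x)=0$ account for a proportion at most $1/K$.

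Finally, fix $x_2,\dots,x_n$ with $F(x)\ne0$. Any prime dividing $\phi(x)$ divides $F(x)$, so only $O(1)$ primes $p>K$ can occur. If such a prime does not divide $d$, then $\phi(e_1)\not\equiv0\pmod p$, and $p\mid\phi(x)$ holds for at most one of the $K$ values of $x_1$. This accounts for a proportion $O(1/K)$.

In total the proportion of bad $x$ is at most $0.46+o(1)$, which is less than $1/2$ for large $B$.\qed

\end{document}
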